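# The quartic law for soft modes of an elastic manifold in a random potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small oscillations about the ground state of a lattice elastic manifold pinned by a smooth short-range Gaussian potential. In every dimension and at every positive strength of the disorder, we prove that the mean number of normal modes per site with frequency below $\omega$ is asymptotic to a positive multiple of $\omega^5$ as $\omega\to0$. The convergence is uniform in the volume and persists as the confining mass is removed. This establishes the $\omega^4$ law predicted by Gurarie and Chalker, in integrated form. We also prove that the linear response decays exponentially, and we find the tail of the local susceptibility.

## 1. Introduction

An interface or a flux line in a medium with impurities is commonly described by the energy

$$
\mathcal E(\varphi)=\frac12\sum_{\{x,z\}:\,x\sim z}(\varphi_x-\varphi_z)^2+\frac{m^2}{2}\sum_x\varphi_x^2+\sum_xV_x(\varphi_x).\tag{1.1}
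$$

Here $x$ runs over a $d$-dimensional lattice, $\varphi_x\in\mathbb R$ is the displacement at $x$, the mass $m$ confines the manifold, and the $V_x$ are independent random potentials. For $d=1$, this is an action functional of the kind that governs the Burgers equation with random kicks.

Small oscillations about the minimizer $\varphi^*$ are determined by the Hessian

$$
H=-\Delta+m^2+\operatorname{diag}\big(V_x''(\varphi_x^*)\big).\tag{1.2}
$$

Its eigenvalues are the squared frequencies $\lambda=\omega^2$. Although $H$ looks like an Anderson Hamiltonian, its potential is sampled at the solution of a global optimization problem. The diagonal entries are therefore dependent, and the spectrum is forced to be nonnegative. The question is how much spectrum lies near zero.

The physical theory starts from the soft potential model of glasses [12, 5]. Related arguments for pinned chains were developed by Aleiner and Ruzin [1] and by Fogler [8].

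Gurarie and Chalker [11] predicted that the density of frequencies in the ground state of a pinned elastic medium is proportional to $\omega^4$, whatever the dimension. They argued from an effective anharmonic oscillator and, for $d=1$, from a connection with Burgers turbulence. The same power has since been observed in simulations of many glasses; see [13].

The Hessian at the global minimum was computed by the replica method in [9], in the limit where the displacement has infinitely many components. Rigorous results in such high-dimensional limits include [3, 16]. The Kac–Rice formula was used in [10] to count the equilibria of a pinned line, and the geometry of the ground state is studied in [6]. We know of no proof of the $\omega^4$ law for (1.1) in any dimension.

In this paper we prove the law for every $d\ge1$. One step resembles an argument in Bakhtin's work on the Burgers equation with Poisson forcing [2, Lemma 5.6]. There the forcing is resampled in a bounded region so as to insert a strongly attracting configuration. The new law is absolutely continuous with respect to the old one, and the minimizers are pinned whatever happens elsewhere. We use a related operation, inserting a well at one site, centered at the ground state. The ground state does not move, and the cost in probability is explicit. One such well shows that the disorder generates a mass. A family of three gives the probability of a soft mode.

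We also use the statistical tilt symmetry [15], the Kac–Rice formula in the manner of [10], and the landscape function of Filoche and Mayboroda [7].

Section 2 defines the model and gives the law of the potential seen from the ground state. Section 3 explains the exponent on a single oscillator, and Section 4 states the main result. In Section 5 we carry out the resampling and obtain the upper bounds. In Section 6 we expand the energy near the ground state. Section 7 derives the asymptotics.

## 2. Gaussian pinning potential

Let $\Lambda=(\mathbb Z/n\mathbb Z)^d$ with $n\ge3$. We write $|x|$ for the graph distance from $x$ to $0$, and $\langle x\rangle=1+|x|$. Put $L=-\Delta+m^2$, where $(-\Delta v)_x=\sum_{z\sim x}(v_x-v_z)$, and assume

$$
e^{-|\Lambda|}\le m\le1.\tag{2.1}
$$

The $V_x$ are independent copies of a centered stationary Gaussian process with covariance

$$
B(y)=\int_{\mathbb R}e^{iqy}S(q)\,dq.
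$$

We assume that $S\ge0$ is even and continuous, has finite moments of all orders, and satisfies $S(0)>0$. An example is $B(y)=b\,e^{-y^2}$ with any $b>0$. The $V_x$ are smooth, and they and their derivatives grow sublinearly, so $\mathcal E$ attains its minimum.

Constants $c,C>0$ depend only on $d$, $S$ and any indicated parameters. The word *uniformly* always includes uniformity in $n$ and $m$.

The potential seen from a configuration $\varphi$ is

$$
G_x(y)=V_x(\varphi_x+y)-V_x(\varphi_x)-yV_x'(\varphi_x).
$$

For deterministic $\varphi$, the $G_x$ are independent with a Gaussian law $\gamma$ that does not depend on $\varphi$. Set

$$
\mathcal A(v)=\tfrac12\langle v,Lv\rangle+\sum_xG_x(v_x),\qquad t_x=G_x''(0),\qquad H=L+\operatorname{diag}(t_x),
$$

and call $G=(G_x)$ *stable* if $\mathcal A(v)\ge0$ for all $v\in\mathbb R^\Lambda$. The set $\mathcal S$ of stable environments is convex. Adding nonnegative functions to the $G_x$ preserves stability. On $\mathcal S$ the matrix $H$ is positive semidefinite.

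**Lemma 2.1.** *Almost surely the ground state $\varphi^*$ is unique and its Hessian is positive definite. The potential seen from $\varphi^*$ has the law*

$$
\mathsf P(dG)=\frac{\det H}{\det L}\,\mathbf 1_{\mathcal S}(G)\prod_x\gamma(dG_x).\tag{2.2}
$$

*Proof.* Consider the tilted energies $\mathcal E(\varphi)-\langle h,\varphi\rangle$. For almost every $h$ the minimizer $\varphi^h$ is unique, because the minimum is a concave function of $h$ and so is differentiable almost everywhere. For almost every $h$ it is also nondegenerate, by Sard's theorem.

The substitution $\varphi\mapsto\varphi+L^{-1}h$ removes the tilt and translates each $V_x$ by a deterministic amount. Hence the first assertion holds at $h=0$, and the law of the potential seen from $\varphi^h$ does not depend on $h$.

A configuration $\varphi$ minimizes the tilted energy exactly when $\nabla\mathcal E(\varphi)=h$ and the potential $G^\varphi$ seen from it is stable. For a probability density $\pi$ on $\mathbb R^\Lambda$ and a functional $\Psi\ge0$, the area formula gives

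$$
\int\pi(h)\Psi(G^{\varphi^h})\,dh=\int\pi\big(L\varphi+V'(\varphi)\big)\,(\Psi\mathbf 1_{\mathcal S}\det H)(G^\varphi)\,d\varphi.
$$

Take expectations. By stationarity, we may replace $(V'(\varphi),G^\varphi)$ on the right by $(V'(0),G^0)$. The integral of $\pi(L\varphi+V'(0))$ over $\varphi$ equals $1/\det L$. ∎

From now on $G$ has the law (2.2), which is invariant under translations of $\Lambda$.

We next choose the functions to be inserted. Let $\sigma^2=B^{(4)}(0)$ be the $\gamma$-variance of $t_x$. The regression of $G_x$ on $t_x$ is given by

$$
w_1(y)=\frac{B''(y)-B''(0)}{\sigma^2}=\frac1{\sigma^2}\int q^2(1-\cos qy)S(q)\,dq.
$$

Take $q_0$ such that $S$ is bounded away from zero on $[-q_0,q_0]$. Take an even function $\chi$ with $\chi(0)=1$ whose Fourier transform is smooth, nonnegative and supported in $[-q_0/2,q_0/2]$. Let $w_2$ and $w_3$ be the multiples of $\chi'(1-\chi)$ and $(1-\chi)^2$ for which the following expansions hold:

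$$
w_1=\tfrac12y^2+O(y^4),\qquad w_2=y^3+O(|y|^5),\qquad w_3=y^4+O(y^6).
$$

The functions $w_1,w_3$ are even, $w_2$ is odd, and

$$
w_1\asymp y^2\wedge1,\qquad |w_2|\le Cw_1,\qquad w_3\asymp y^4\wedge1.\tag{2.3}
$$

All three belong to the Cameron–Martin space of $\gamma$. They are orthogonal there: $w_1$ represents a multiple of the functional $G\mapsto G''(0)$, which vanishes on $w_2$ and $w_3$, and the latter two have opposite parity. Therefore

$$
G_x=G_x^\circ+t_xw_1+\beta_xw_2+\theta_xw_3,\tag{2.4}
$$

where the four components are independent under $\gamma$, and $t_x,\beta_x,\theta_x$ are nondegenerate centered Gaussian variables.

Let $T_jg$ be the Taylor polynomial of $g$ of degree $j$ at zero. Define

$$
[g]=\sum_{j=1}^4\sup_{y\ne0}\frac{|g(y)-T_jg(y)|}{|y|^{j+1}}+\sup_{y\ne0}\frac{|g'(y)-yg''(0)|}{y^2},
$$

$$
N_x=1+[G_x^\circ]+|t_x|+|\beta_x|+|\theta_x|.
$$

Then $[G_x]\le CN_x$. In particular, $CN_x$ bounds the coefficients $\xi_x=G_x'''(0)/6$ and $\eta_x=G_x^{(4)}(0)/24$.

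**Lemma 2.2.** *For every $p<\infty$, $\mathsf EN_x^p\le C_p$.*

*Proof.* By the matrix-tree theorem, the product of the nonzero eigenvalues of $-\Delta$ is at least $1$. Hence $\det L\ge m^2\ge e^{-2|\Lambda|}$. The inequalities of Jensen and Hadamard, together with Fernique's theorem, give

$$
e^{|\Lambda|\mathsf EN_0}\le\mathsf Ee^{\sum_xN_x}\le\frac1{\det L}\Big(\int(2d+1+|t_0|)\,e^{N_0}\,d\gamma\Big)^{|\Lambda|}\le C^{|\Lambda|}.
$$

Thus $\mathsf EN_0\le C$.

The determinant is log-concave on positive semidefinite matrices, and $\mathcal S$ is defined by countably many affine inequalities. Keep finitely many of these inequalities, together with $H\ge0$, and normalize the resulting measure. By Prékopa's theorem [14], any finite family of linear functionals of $G$ then has a log-concave law. These measures converge to $\mathsf P$ in total variation, so the same is true under $\mathsf P$.

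Borell's lemma [4] states that $(\mathsf EX^p)^{1/p}\le Cp\,\mathsf EX$ for a seminorm $X$ of a log-concave random vector and $p\ge1$, with an absolute constant $C$. Since $N_0-1$ is an increasing limit of such seminorms, the lemma follows. ∎

## 3. Geometry of a soft mode

This section is heuristic and is not used in the proofs. Consider one oscillator whose potential, measured from a critical point, is

$$
U(y)=\tfrac12sy^2+by^3+\zeta y^4,\qquad\zeta>0.
$$

The origin is a nondegenerate local minimum when $s>0$. It is a global minimum when, in addition,

$$
b^2\le2s\zeta.\tag{3.1}
$$

Suppose that $(s,b)$ has a smooth density at a fixed point of the landscape. Sampling at a critical point multiplies this density by the Jacobian $s$. So the probability that $s\le\lambda$ is of order $\lambda^2$ at a typical local minimum. At a global minimum, (3.1) reduces it to a multiple of

$$
\int_0^\lambda s\cdot2\sqrt{2s\zeta}\,ds=\frac{4\sqrt2}{5}\sqrt\zeta\,\lambda^{5/2}.\tag{3.2}
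$$

This is the argument of [11]. To apply it to (1.1), we minimize the energy over all sites but one, and three difficulties arise. The resulting potential need not be smooth, since a small displacement could trigger a distant rearrangement. Its effective quartic coefficient is unbounded and must have enough moments. Finally, small eigenvalues could come from extended modes that no single oscillator describes.

## 4. Main result

Let $\Gamma=H^{-1}$, and define the integrated density of states by

$$
\mathcal N(\lambda)=\frac1{|\Lambda|}\,\mathsf E\,\#\{\text{eigenvalues of }H\text{ in }[0,\lambda]\}.
$$

**Theorem 4.1.** *Let $d\ge1$. Under the assumptions of Section 2, the following hold.*

1. *Let $m_*^2>0$ be the mean of an $N(0,\sigma^2)$ variable conditioned to exceed $-2d-1$. Then for all $x,z$,*
$$
0\le\mathsf E\,\Gamma(x,z)\le(-\Delta+m^2+m_*^2)^{-1}(x,z).
$$

2. *For all $\lambda>0$, $\mathcal N(\lambda)\le C\lambda^{5/2}$.*

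3. *There are numbers $\kappa_{n,m}\in[c,C]$ such that*
$$
\lim_{\lambda\downarrow0}\ \sup_{n,m}\ \big|\lambda^{-5/2}\mathcal N(\lambda)-\kappa_{n,m}\big|=0.
$$

4. *There are numbers $\kappa'_{n,m}\in[c,C]$ such that, uniformly,*
$$
A^{5/2}\,\mathsf P\{\Gamma(0,0)\ge A\}-\kappa'_{n,m}\to0,\qquad A\to\infty.
$$

5. *For all $\lambda>0$ and $J\ge1$, there is a random set $D\subset\Lambda$ with $\mathsf E|D|\le C(J\lambda)^{5/2}|\Lambda|$ that has the following property. Every unit vector $v$ in the spectral subspace of $H$ for $[0,\lambda]$ satisfies $\sum_{x\notin D}v_x^2\le1/J$.*

**Remark 4.1.** In terms of frequency, part (3) reads $\mathcal N(\omega^2)\sim\kappa_{n,m}\omega^5$. By uniformity, every weak limit of the measures $d\mathcal N$ as $n\to\infty$ obeys the same law with a constant in $[c,C]$. The mass may tend to zero along the sequence, subject only to (2.1).

**Remark 4.2.** Part (1) says that arbitrarily weak disorder screens the linear response, even when $m\to0$. It concerns infinitesimal oscillations and does not include jumps between minima.

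**Remark 4.3.** By part (5), the soft modes are carried by a set that has, on average, a bounded number of sites per mode.

**Remark 4.4.** The theorem concerns the integrated density of states of the scalar model (1.1). We make no claim about the pointwise density, about vector displacements, or about particle models of glasses.

## 5. Resampling the potential at one site

A positive definite matrix with nonpositive off-diagonal entries has a nonnegative inverse. Thus $\Gamma\ge0$ entrywise. We begin with the effect of inserting $w_1$ alone.

*Proof of part (1).* Fix every component of the environment except $t_x$. Since $w_1\ge0$, the stable values of $t_x$ form either the empty set or a half-line $[t_*,\infty)$. Stability implies $H(x,x)\ge0$, so $t_*\ge-2d-1$.

The cofactor $\Gamma(x,z)\det H$ does not depend on $t_x$, and it is nonnegative for almost every stable environment. The Gaussian mean of $t_x$ on $[t_*,\infty)$ increases with $t_*$, so it is at least $m_*^2$. By (2.2),

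$$
\mathsf E[t_x\Gamma(x,z)]\ge m_*^2\,\mathsf E\Gamma(x,z).
$$

These expectations are finite because the cofactors are polynomials in the $t_z$. Taking expectations in $H\Gamma=I$ gives $(L+m_*^2)\,\mathsf E\Gamma\le I$ entrywise. Now multiply by the nonnegative matrix $(L+m_*^2)^{-1}$. ∎

The Neumann series for this last matrix shows that, for some $\alpha>0$,

$$
\mathsf E\Gamma(x,z)\le Ce^{-4\alpha|x-z|}.\tag{5.1}
$$

We now work at the site $0$. Write $p=(t,\beta,\theta)$ for its coordinates in (2.4), with $|p|=|t|+|\beta|+|\theta|$, and let $\rho$ be their Gaussian density under $\gamma$. Let $\mathcal F$ be generated by $G_0^\circ$ and the $G_z$, $z\ne0$.

Let $\Gamma^\circ$ be the inverse of the restriction of $H$ to $\Lambda\setminus\{0\}$, extended by zero. Put

$$
s=\frac1{\Gamma(0,0)},\qquad f=s\,\Gamma(\cdot,0),\qquad a=s-t.
$$

By the Schur complement formula, $f$, $a$ and $\Gamma^\circ$ are $\mathcal F$-measurable, and $\det H$ is $s$ times an $\mathcal F$-measurable factor. Moreover, $f_0=1$, $Hf=s\delta_0$, and

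$$
\Gamma=\Gamma^\circ+s^{-1}f\otimes f,\qquad0\le\Gamma^\circ\le\Gamma\ \text{entrywise}.\tag{5.2}
$$

Since $f$ minimizes $\langle v,Hv\rangle$ subject to $v_0=1$, we have $a\le2d+1$ and $s\le CN_0$.

The effective potential at the origin has the form

$$
U_p(y):=\inf_{v_0=y}\mathcal A(v)=W(y)+tw_1(y)+\beta w_2(y)+\theta w_3(y),
$$

where $W$ is $\mathcal F$-measurable. Let $\Sigma=\{p:U_p\ge0\}$. By Lemma 2.1, the conditional density of $p$ given $\mathcal F$ is

$$
Z^{-1}(a+t)\,\mathbf 1_\Sigma(p)\,\rho(p),\tag{5.3}
$$

where $Z$ is the normalizing constant. When $p$ is varied, $s$ stands for $a+t$.

Define the *stability margin* at $z$ by

$$
\mathfrak d_z=\sup\{\delta:\ \mathcal A(v)\ge\delta\,w_1(v_z)\text{ for all }v\}.
$$

**Lemma 5.1.** *For $0<\delta\le1$, $\mathsf P\{\mathfrak d_z\le\delta\}\le C\delta$ and $\mathsf P\{s\le\delta\}\le C\delta^2$.*

*Proof.* We may take $z=0$. Condition on everything except $t$. The density of $t$ is proportional to $(a+t)e^{-t^2/2\sigma^2}$ on $[t_*,\infty)$, where $t_*\ge-a\ge-2d-1$. Also $\mathfrak d_0=t-t_*$.

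Put $r=1+|t_*|$, and note that $r\le CN_0$. For $t_1\in[t_*,t_*+1]$, the interval $[t_1+1/r,t_1+2/r]$ has unnormalized mass at least

$$
c\,r^{-1}\max(a+t_1,r^{-1})\,e^{-t_1^2/2\sigma^2}.
$$

So the normalized density at $t_1$ is at most $Cr\min(1,r(a+t_1))$.

Both events lie in $\{t\le t_*+\delta\}$. Their conditional probabilities are therefore at most $Cr\delta$ and $Cr^2\delta^2$. Apply Lemma 2.2. ∎

To gain the additional power $1/2$, we use the cubic term. Put

$$
R=\sum_zN_zf_z^4,\qquad\beta_*=\beta-\sum_z\xi_zf_z^3.
$$

The variable $\beta_*$ is $\mathcal F$-measurable, because $\xi_0-\beta$ depends only on $G_0^\circ$. For $p\in\Sigma$ and every $y$,

$$
0\le\mathcal A(yf)\le\tfrac12sy^2+(\beta-\beta_*)y^3+CRy^4.
$$

Consequently $s\ge0$ and

$$
(\beta-\beta_*)^2\le CsR\qquad\text{on }\Sigma.\tag{5.4}
$$

**Lemma 5.2.** *Let $Y=\mathsf E[N_0^5\sqrt R\mid\mathcal F]$. Almost surely, for all $\varepsilon>0$,*

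$$
\mathsf P\{s\le\varepsilon\mid\mathcal F\}\le C\varepsilon^{5/2}\,Y.
$$

*Proof.* Fix the data in $\mathcal F$, and let *mass* refer to the measure $s\,\mathbf 1_\Sigma\,\rho\,dp$. For $j\ge1$, let

$$
E_j=\{p\in\Sigma:\ s\le\varepsilon,\ j-1\le|p|<j\},
$$

and let $R_j$ be the value of $R$ when $|p|=j$. On $E_j$, the coordinate $t$ lies in an interval of length $\varepsilon$, and $\theta$ lies in one of length $2j$. By (5.4), $\beta$ lies in an interval of length $C\sqrt{\varepsilon R_j}$.

If $E_j$ is nonempty, choose $p_j\in E_j$ with $\rho(p_j)\ge\frac12\sup_{E_j}\rho$. Then

$$
\operatorname{mass}(E_j)\le C\varepsilon^{5/2}j\sqrt{R_j}\,\rho(p_j).
$$

We now insert a well. Consider the box

$$
E_j'=p_j+[1/j,2/j]\times[-c_0/j,c_0/j]\times[0,1/j],
$$

where $c_0\in(0,1]$ satisfies $c_0|w_2|\le w_1$. Passing from $p_j$ to a point of $E_j'$ adds a nonnegative function to $G_0$, so $E_j'\subset\Sigma$. On this box $s\ge1/j$ and $\rho\ge c\rho(p_j)$. Hence

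$$
\operatorname{mass}(E_j')\ge cj^{-4}\rho(p_j).
$$

On $E_j'$ we also have $\big||p|-j\big|\le5$, so $j\le CN_0$ and $R_j\le CR$. Dividing by $Z$, we obtain

$$
\mathsf P(E_j\mid\mathcal F)\le C\varepsilon^{5/2}\,\mathsf E\big[N_0^5\sqrt R\,;\ \big||p|-j\big|\le5\ \big|\ \mathcal F\big].
$$

Sum over $j$. ∎

Let $u=\Gamma\mathbf 1$ be the landscape function. It is positive, and $u_0=\|f\|_1/s$.

**Lemma 5.3.** *We have $\mathsf EY^2\le C$. For every $F\in\mathcal F$ and $\varepsilon>0$,*

$$
\mathsf P(\{u_0\ge1/\varepsilon\}\cap F)\le C\varepsilon^{5/2}\,\mathsf P(F)^{1/21}.\tag{5.5}
$$

*Proof.* Suppose that, for some $r>1$, all moments of $\Gamma(0,0)$ of order less than $r$ are uniformly bounded. Since $\Gamma(0,z)^2\le\Gamma(0,0)\Gamma(z,z)$, we have

$$
f_z^2\le CN_0\Gamma(z,z),\qquad f_z\le CN_0\Gamma(0,z).
$$

By Lemma 2.2, the first inequality bounds all moments of $f_z$ of order less than $2r$. The second, with (5.1), gives $\mathsf Ef_z^{1/2}\le Ce^{-2\alpha|z|}$. Interpolation yields

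$$
\|f_z\|_{L^q}\le C_qe^{-c_q|z|},\qquad1\le q<2r.
$$

Now use $\sqrt R\le\sum_z\sqrt{N_z}f_z^2$ and the inequalities of Minkowski and Hölder. They show that $\|f\|_1$ is bounded in $L^q$ for $q<2r$, and that $Y$ is bounded in $L^q$ for $q<r$.

Lemma 5.1 allows $r=2$. Hence $\mathsf EY\le C$, and Lemma 5.2 gives $\mathsf P\{s\le\varepsilon\}\le C\varepsilon^{5/2}$. We can therefore repeat the argument with $r=5/2$.

This bounds $Y$ in $L^2$. It also bounds $\|f\|_1^{5/2}Y$ in $L^{21/20}$, because $\frac12+\frac25<\frac{20}{21}$. Apply Lemma 5.2 with $\varepsilon\|f\|_1$ in place of $\varepsilon$. The left side of (5.5) is at most $C\varepsilon^{5/2}\mathsf E[\|f\|_1^{5/2}Y;F]$, and Hölder's inequality completes the proof. ∎

*Proof of parts (2) and (5).* Since $Hu=\mathbf 1$, every vector $v$ satisfies

$$
\langle v,Hv\rangle=\sum_{\{x,z\}:\,x\sim z}u_xu_z\Big(\frac{v_x}{u_x}-\frac{v_z}{u_z}\Big)^2+\sum_x\frac{v_x^2}{u_x}.
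$$

Take $D=\{x:u_x\ge1/(J\lambda)\}$. If $\langle v,Hv\rangle\le\lambda$, the identity gives $\sum_{x\notin D}v_x^2\le1/J$. Together with (5.5), this proves part (5).

Let $\Pi$ be the spectral projection for $[0,\lambda]$, and put $X=\Pi(0,0)\le1$. Then $\mathcal N(\lambda)=\mathsf EX$. Sum the last inequality over an orthonormal basis of the range of $\Pi$. By translation invariance,

$$
\mathsf E[X;\ u_0<1/(J\lambda)]\le\mathcal N(\lambda)/J.\tag{5.6}
$$

With $J=2$ we get $\mathcal N(\lambda)\le2\,\mathsf P\{u_0\ge1/(2\lambda)\}\le C\lambda^{5/2}$. ∎

## 6. Expanding the effective potential

We next show that a small displacement at the origin usually causes no distant rearrangement that could spoil the quartic expansion.

For $K\ge1$, let $\mathcal R_K\in\mathcal F$ be the event on which the following three conditions hold:

- the quantities $|a|$, $|\beta_*|$, $[G_0^\circ]$, $\|f\|_1$, $\langle f,\Gamma^\circ f\rangle$ and $\sum_{z\ne0}N_zf_z^4$ are at most $K$;
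- $W(y)\ge-K$ for all $y$;
- there is a number $\zeta^\circ\in[-K,K]$ such that

$$
\big|W(y)-\tfrac12ay^2+\beta_*y^3-\zeta^\circ y^4\big|\le K|y|^5,\qquad|y|\le1/K.\tag{6.1}
$$

These events increase with $K$, and $\zeta^\circ$ does not depend on $K$.

**Lemma 6.1.** *As $K\to\infty$, $\mathsf P(\mathcal R_K)\to1$ uniformly.*

*Proof.* Consider the event on which, for all $z,z'$,

$$
N_z\le M\langle z\rangle,\qquad\mathfrak d_z\ge M^{-1}\langle z\rangle^{-d-1},\qquad\Gamma(z,z')\le M\langle z\rangle^{d+1}e^{-3\alpha|z-z'|}.\tag{6.2}
$$

By Lemma 2.2, Lemma 5.1, estimate (5.1) and a union bound, its probability is at least $1-C/M$. It suffices to show that (6.2) implies $\mathcal R_K$ for some $K=K(M)$. In this proof, the constants and the required smallness of $y$ may depend on $M$.

By (6.2), $f_z\le Ce^{-3\alpha|z|}$. This and (5.2) give the first condition. The second holds because $U_p\ge0$ and the $w_i$ are bounded. It remains to expand $U_p$.

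*Step 1: a first bound on the response.* Let $y\ne0$ be small, and let $v$ minimize $\mathcal A$ subject to $v_0=y$. Put

$$
\ell=\lceil2\alpha^{-1}\log(1/|y|)\rceil,\qquad T=4\ell.
$$

By the definition of the margins,

$$
\mathfrak d_z\,w_1(v_z)\le\mathcal A(v)\le\mathcal A(y\delta_0)\le Cy^2.
$$

Using (2.3) and (6.2), we get

$$
|v_z|\le C\langle z\rangle^{(d+1)/2}|y|\le|y|^{3/4},\qquad|z|\le T+1.\tag{6.3}
$$

*Step 2: exponential decay.* For $z\ne0$, minimality gives $(Lv)_z+G_z'(v_z)=0$. Therefore

$$
|(Hv)_z|\le CN_zv_z^2\le|y|^{1/2}|v_z|,\qquad0<|z|\le T.
$$

Also $|(Hv)_0|\le C|y|$ by (6.3). The truncation $\tilde v=v\mathbf 1_{\{|z|\le T\}}$ thus satisfies

$$
|H\tilde v|\le C|y|\delta_0+|y|^{1/2}|\tilde v|+C|y|^{3/4}\mathbf 1_{\{T\le|z|\le T+1\}}.\tag{6.4}
$$

The last term is absent if the torus is too small to contain such sites.

Introduce the weight

$$
\varpi_z=|y|e^{-\alpha|z|}+e^{-\alpha(T-|z|)}.
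$$

It satisfies $\varpi_{z'}\le e^{\alpha|z-z'|}\varpi_z$, so (6.2) gives $(\Gamma\varpi)_z\le CT^{d+1}\varpi_z$ for $|z|\le T$. Moreover, $|y|\Gamma(z,0)\le C\varpi_z$, and the indicator in (6.4) is at most $\varpi$.

Apply the nonnegative matrix $\Gamma$ to (6.4). For $A=\max_z|\tilde v_z|/\varpi_z$ we obtain

$$
A\le C+CT^{d+1}\big(|y|^{1/2}A+|y|^{3/4}\big).
$$

Hence $A\le C$ for small $y$. When $|z|\le\ell+1$, the first term of $\varpi_z$ dominates the second, and so

$$
|v_z|\le C|y|e^{-\alpha|z|}.\tag{6.5}
$$

*Step 3: removing the distant sites.* Write $v=v'+v''$, where $v'=v\mathbf 1_{\{|z|\le\ell\}}$. Since $G_z(0)=0$,

$$
\mathcal A(v)=\mathcal A(v')+\mathcal A(v'')+\langle v',Lv''\rangle.
$$

The middle term is nonnegative by stability. The last involves only edges between the spheres of radii $\ell$ and $\ell+1$. By (6.5), its absolute value is at most $C\ell^dy^2e^{-2\alpha\ell}\le|y|^5$.

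Thus $U_p(y)$ differs by at most $|y|^5$ from the infimum of $\mathcal A$ over the vectors with $v_0=y$ that satisfy (6.5) at *every* site. The constant in (6.5) may be enlarged without affecting this conclusion.

*Step 4: the expansion.* Write such a vector as $v=yf+h$, where $h_0=0$, and put $Q(h)=\langle h,Hh\rangle$. Then

$$
Q(v)=sy^2+Q(h),\qquad h_z^2\le\Gamma(z,z)Q(h),\qquad|h_z|\le C|y|e^{-\alpha|z|}.
$$

Expand each $G_z$ to fourth order, and let $g_z=3\xi_zf_z^2$. The exponential factors absorb all the polynomial factors in (6.2), and we find

$$
\begin{aligned}
\mathcal A(v)={}&\tfrac12sy^2+(\beta-\beta_*)y^3+y^4\sum_z\eta_zf_z^4+\tfrac12Q(h)+y^2\langle g,h\rangle\\
&+O\big(|y|Q(h)+|y|^3\sqrt{Q(h)}+|y|^5\big).
\end{aligned}
$$

Put $h^*=-\Gamma^\circ g$. By (5.2) and (6.2), $|h_z^*|\le Ce^{-3\alpha|z|}$ and $Q(h^*)\le C$. Completing the square gives

$$
\tfrac12Q(h)+y^2\langle g,h\rangle=\tfrac12Q(h-y^2h^*)-\tfrac12y^4Q(h^*).
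$$

The error term above is $O\big(|y|Q(h-y^2h^*)+|y|^5\big)$, and its first part is absorbed by the square. The choice $h=y^2h^*$ is admissible. Therefore

$$
U_p(y)=\tfrac12sy^2+(\beta-\beta_*)y^3+\Big(\sum_z\eta_zf_z^4-\tfrac12Q(h^*)\Big)y^4+O(|y|^5),
$$

with a bounded quartic coefficient. Subtracting $tw_1+\beta w_2+\theta w_3$ yields (6.1). ∎

## 7. The behavior of $\mathcal N(\lambda)$ as $\lambda\to0$

We first make the computation (3.2) rigorous. The third well $w_3$ serves two purposes here. It separates the environments that remain stable as $s\to0$ from those that do not, and it shows that the former have positive weight.

**Lemma 7.1.** *There is an $\mathcal F$-measurable random variable $k$ such that, for every $K$,*

$$
\varepsilon^{-5/2}\,\mathsf P\{s\le\varepsilon\mid\mathcal F\}\to k,\qquad\varepsilon\downarrow0,
$$

*uniformly on $\mathcal R_K$. On this event, $c_K\le k\le C_K$.*

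*Proof.* We work on $\mathcal R_K$, and constants may depend on $K$.

We have $W\ge-C(y^2\wedge1)$. So $\Sigma$ contains a fixed box on which $t$ is large and $s\ge1$. This gives $Z\ge c$, while $Z\le C$ follows from $|a|\le K$.

Consider the potential whose quadratic and cubic terms vanish:

$$
\bar U_\theta=W-aw_1+\beta_*w_2+\theta w_3.
$$

By (6.1), near zero,

$$
\bar U_\theta(y)=\zeta(\theta)y^4+O\big((1+|\theta|)|y|^5\big),\qquad\zeta(\theta)=\zeta^\circ-\frac{a\,w_1^{(4)}(0)}{24}+\theta.
$$

Let $\theta_*=\inf\{\theta:\bar U_\theta\ge0\}$. Since $\bar U_0\ge-C(y^4\wedge1)$, (2.3) gives $\theta_*\le C$. In other words, a strong enough quartic well restores stability. Nonnegativity of $\bar U_\theta$ forces $\zeta(\theta)\ge0$, so also $\theta_*\ge-C$. For $\theta\ge\theta_*$,

$$
\bar U_\theta(y)\ge c(\theta-\theta_*)(y^4\wedge1),\qquad\zeta(\theta)\ge\theta-\theta_*.\tag{7.1}
$$

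For $p=(s-a,\beta_*+b,\theta)$ we have $U_p=\bar U_\theta+sw_1+bw_2$. Let $I(s,\theta)$ be the set of $b$ for which $U_p\ge0$. When $s\le1$, (5.4) gives $b^2\le Cs(1+|b|+|\theta|)$ on this set. Hence

$$
|b|\le C\sqrt{s(1+|\theta|)},\qquad b\in I(s,\theta).\tag{7.2}
$$

Fix $J$ and $\delta>0$, and suppose that $|\theta|\le J$. Constants may now depend on $J$ as well. For $|b|\le C\sqrt s$ and small $r>0$,

$$
\begin{aligned}
U_p(y)&=\tfrac12sy^2+by^3+\big(\zeta(\theta)+O(r+s)\big)y^4,&&|y|\le r,\\
U_p(y)&=\bar U_\theta(y)+O(\sqrt s),&&y\in\mathbb R.
\end{aligned}\tag{7.3}
$$

*The case $\theta\ge\theta_*+\delta$.* Given $\tau\in(0,\delta)$, take $r$ and then $s$ so small that the error $O(r+s)$ is at most $\tau$. By (7.1) and (7.3), $U_p>0$ for $|y|\ge r$ once $s$ is small enough.

If $b^2\le2s(\zeta(\theta)-\tau)$, then $U_p\ge0$ for $|y|\le r$ too. If $b^2>2s(\zeta(\theta)+\tau)$, then $U_p<0$ at

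$$
y=-\frac{b}{2(\zeta(\theta)+\tau)},
$$

and this point lies in $[-r,r]$ for small $s$. Thus

$$
s^{-1/2}|I(s,\theta)|\to2\sqrt{2\zeta(\theta)},\qquad s\downarrow0.
$$

*The case $\theta\le\theta_*-\delta$.* We claim that $I(s,\theta)$ is empty for small $s$. Otherwise (7.3) gives $\bar U_\theta\ge-C\sqrt s$ everywhere. Evaluating at $y=r$, we get

$$
\zeta(\theta)\ge-Cr-C\sqrt s\,r^{-4}.
$$

Take $r$ and then $s$ small in terms of $\delta$. The Taylor expansion shows that $\bar U_{\theta+\delta/2}\ge0$ on $[-r,r]$. Outside this interval,

$$
\bar U_{\theta+\delta/2}\ge c\delta r^4-C\sqrt s>0.
$$

This contradicts the definition of $\theta_*$.

In both cases, the required smallness depends only on $K,J,\delta$ and $\tau$. Now integrate (5.3) over $s\le\varepsilon$ and divide by $\varepsilon^{5/2}$. By (7.2), the strip $|\theta-\theta_*|<\delta$ contributes $O(\delta)$. By (7.2) and Gaussian decay, the contribution of $|\theta|>J$ tends to zero as $J\to\infty$, uniformly in $\varepsilon\le1$. The limit is therefore

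$$
k=\frac{4\sqrt2}{5Z}\int_{\theta_*}^\infty\rho(-a,\beta_*,\theta)\sqrt{\zeta(\theta)}\,d\theta.\tag{7.4}
$$

The bounds on $k$ follow from (7.1) and the bounds on $Z,a,\beta_*,\zeta^\circ$ and $\theta_*$. By Lemma 6.1, $k$ is defined almost surely. ∎

*Proof of part (4).* By Lemmas 5.2 and 5.3,

$$
\mathsf P(\{s\le\varepsilon\}\setminus\mathcal R_K)\le C\varepsilon^{5/2}\,\mathsf P(\mathcal R_K^c)^{1/2}.
$$

Lemma 5.2 also gives $k\le CY$. Lemmas 6.1 and 7.1 now prove the assertion with $\kappa'_{n,m}=\mathsf Ek$. For the lower bound on this constant, choose $K$ with $\mathsf P(\mathcal R_K)\ge1/2$. ∎

It remains to pass from the susceptibility to the spectrum. The next lemma says that $f$ behaves like an eigenvector with eigenvalue $s/\|f\|_2^2$. Recall that $X=\Pi(0,0)$.

**Lemma 7.2.** *On $\mathcal R_K$, for $0<\delta<1$,*

$$
X\le\frac{\mathbf 1\{s\le(1+\delta)\lambda\|f\|_2^2\}}{(1-\delta)\|f\|_2^2}+\frac{K\lambda}{\delta^2},
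$$

$$
X\ge\Big(1-\frac{Ks}{\delta^2}\Big)\frac{\mathbf 1\{s\le(1-\delta)\lambda\|f\|_2^2\}}{(1+\delta)\|f\|_2^2}.
$$

*Proof.* Let $\nu$ be the spectral measure of $H$ for the vector $\delta_0$. By (5.2),

$$
\int\frac{\nu(d\mu)}{\mu}=\frac1s,\qquad\int\frac{\nu(d\mu)}{\mu^2}=\frac{\|f\|_2^2}{s^2},\qquad\int\frac{\nu(d\mu)}{\mu^3}=\frac{\|f\|_2^4}{s^3}+\frac{\langle f,\Gamma^\circ f\rangle}{s^2}.
$$

Put $\mu_0=s/\|f\|_2^2$, and consider the probability measure $\pi(d\mu)=s\,\nu(d\mu)/\mu$. Under $\pi$, the variable $\mu_0/\mu$ has mean $1$ and variance

$$
s\,\langle f,\Gamma^\circ f\rangle\,\|f\|_2^{-4}\le Ks.
$$

By Chebyshev's inequality, $\pi\{|\mu_0/\mu-1|>\delta\}\le Ks/\delta^2$. Split the integral

$$
X=\int_{\mu\le\lambda}\frac\mu s\,\pi(d\mu)
$$

over this set and its complement. The set contributes at most $K\lambda/\delta^2$. On the complement, $\mu_0/(1+\delta)\le\mu\le\mu_0/(1-\delta)$. Both inequalities follow. ∎

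*Proof of part (3).* By (5.5), (5.6) and part (2), for every $J\ge1$,

$$
\mathsf E[X;\mathcal R_K^c]\le C\big(J^{-1}+J^{5/2}\mathsf P(\mathcal R_K^c)^{1/21}\big)\lambda^{5/2}.
$$

Lemma 6.1 therefore provides numbers $\epsilon_K\to0$, independent of $n,m$ and $\lambda$, such that

$$
\mathsf E[X;\mathcal R_K^c]\le\epsilon_K\lambda^{5/2}.\tag{7.5}
$$

Next we work on $\mathcal R_K$. Apply the upper bound of Lemma 7.2 where $u_0\ge1/(J\lambda)$, and use (5.6) elsewhere. By (5.5),

$$
\begin{aligned}
\mathsf E[X;\mathcal R_K]\le{}&\frac1{1-\delta}\,\mathsf E\Big[\|f\|_2^{-2}\,\mathsf P\{s\le(1+\delta)\lambda\|f\|_2^2\mid\mathcal F\};\ \mathcal R_K\Big]\\
&+\frac{CK\lambda}{\delta^2}(J\lambda)^{5/2}+\frac{C\lambda^{5/2}}J.
\end{aligned}
$$

The lower bound of Lemma 7.2 gives the corresponding inequality in the other direction. On $\mathcal R_K$ we have $1\le\|f\|_2\le K$, so Lemma 7.1 applies. Let $\lambda\to0$, and then let $\delta\to0$ and $J\to\infty$. We obtain, uniformly,

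$$
\lambda^{-5/2}\,\mathsf E[X;\mathcal R_K]-\kappa^{(K)}\to0,\qquad\text{where }\ \kappa^{(K)}=\mathsf E\big[\|f\|_2^3\,k;\ \mathcal R_K\big].\tag{7.6}
$$

For $K'>K$, (7.5) and (7.6) imply $0\le\kappa^{(K')}-\kappa^{(K)}\le\epsilon_K$. Hence $\kappa^{(K)}$ converges uniformly to

$$
\kappa_{n,m}=\mathsf E\big[\|f\|_2^3\,k\big].
$$

Combining (7.5) and (7.6) proves the limit in part (3). Finally, $\kappa_{n,m}\le C$ by part (2), and $\kappa_{n,m}\ge\mathsf Ek\ge c$ by part (4). ∎

## References

[1] I. L. Aleiner and I. M. Ruzin. Density of states of localized phonons in a pinned Wigner crystal. *Phys. Rev. Lett.* **72** (1994), 1056.

[2] Y. Bakhtin. The Burgers equation with Poisson random forcing. *Ann. Probab.* **41** (2013), 2961–2989.

[3] G. Ben Arous, P. Bourgade and B. McKenna. Landscape complexity beyond invariance and the elastic manifold. arXiv:2105.05051.

[4] C. Borell. Convex measures on locally convex spaces. *Ark. Mat.* **12** (1974), 239–252.

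[5] U. Buchenau, Yu. M. Galperin, V. L. Gurevich and H. R. Schober. Anharmonic potentials and vibrational localization in glasses. *Phys. Rev. B* **43** (1991), 5039.

[6] B. Dembin, D. Elboim, D. Hadas and R. Peled. Minimal surfaces in random environment. arXiv:2401.06768.

[7] M. Filoche and S. Mayboroda. Universal mechanism for Anderson and weak localization. *Proc. Natl. Acad. Sci. USA* **109** (2012), 14761–14766.

[8] M. M. Fogler. Low-frequency dynamics of disordered XY spin chains and pinned density waves. *Phys. Rev. Lett.* **88** (2002), 186402.

[9] Y. V. Fyodorov and P. Le Doussal. Manifolds pinned by a high-dimensional random landscape: Hessian at the global energy minimum. *J. Stat. Phys.* **179** (2020), 176–215.

[10] Y. V. Fyodorov, P. Le Doussal, A. Rosso and C. Texier. Exponential number of equilibria and depinning threshold for a directed polymer in a random potential. *Ann. Physics* **397** (2018), 1–64.

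[11] V. Gurarie and J. T. Chalker. Bosonic excitations in random media. *Phys. Rev. B* **68** (2003), 134207.

[12] M. A. Il'in, V. G. Karpov and D. A. Parshin. Parameters of soft atomic potentials in glasses. *Sov. Phys. JETP* **65** (1987), 165.

[13] E. Lerner and E. Bouchbinder. Low-energy quasilocalized excitations in structural glasses. *J. Chem. Phys.* **155** (2021), 200901.

[14] A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* **34** (1973), 335–343.

[15] U. Schulz, J. Villain, E. Brézin and H. Orland. Thermal fluctuations in some random field models. *J. Stat. Phys.* **51** (1988), 1–27.

[16] H. Xu and Q. Zeng. Hessian spectrum at the global minimum and topology trivialization of locally isotropic Gaussian random fields. arXiv:2210.15254.
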